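\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Ordered $K_0$-groups of simple $C^*$-algebras]
{Every countable simple ordered group is the $K_0$-group of a simple $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every countable simple ordered abelian group, however badly
perforated, is the ordered $K_0$-group of a simple separable unital
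quasidiagonal $C^*$-algebra. The $K_1$-group, the simplex of traces and a
surjective pairing can be prescribed at the same time. Every order structure on
$\Z$ is realized by a simple unital inductive limit of subhomogeneous
$C^*$-algebras. The main step is to express the rounding operation of integer
programming by Chern classes modulo $2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Along with a classification theorem one wants a description of the values taken
by the invariant. Mygind \cite{M} gave both for simple inductive limits of circle
algebras with dimension drops, extending work of Villadsen \cite{V0} and Thomsen
\cite{Th}. Elliott \cite{E} realized every invariant whose $K_0$-group is weakly
unperforated. Absorption of the Jiang--Su algebra forces weak unperforation
\cite{GJS}, so the range is known for the $C^*$-algebras covered by the present
classification theorem (see \cite{CGSTW}, and \cite{EHSSTW} for its regularity
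hypothesis).

Much less is known about simple $C^*$-algebras in general. Villadsen \cite{V1}
discovered that their $K_0$-groups can be perforated. Elliott and Villadsen
\cite{EV} realized $\Z$ with the positive cone $\{0,2,3,\dots\}$. Toms \cite{T}
realized a larger family of cones in $\Z$ and left open whether all of them
occur. As far as we know, the question of which ordered groups are $K_0$-groups
of simple $C^*$-algebras has remained open even for the group $\Z$.

In this paper we answer that question, and we control the rest of the Elliott
invariant as well (see Theorem \ref{main}):

\begin{thm}\label{A}
Let $G$ be a countable simple ordered abelian group with order unit $u\neq0$, let
$H$ be a countable abelian group, let $\Delta$ be a metrizable Choquet simplex,
and let $r:\Delta\to SG$ be a continuous affine surjection onto the state space
of $G$. Then there is a simple separable unital quasidiagonal $C^*$-algebra $A$
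with
$$
\bigl(K_0(A),K_0(A)^+,[1],K_1(A),T(A),r_A\bigr)\cong(G,G^+,u,H,\Delta,r).
$$
\end{thm}

The $K_0$-group of a simple separable unital stably finite $C^*$-algebra is a
countable simple ordered group, so the condition on $G$ is necessary. The
conditions on $\Delta$ and $r$ are necessary whenever all quasitraces are traces
\cite{BR}. Thus no further restriction on the invariant exists.

We do not claim that the algebras of Theorem \ref{A} are nuclear, and we do not
know whether they can always be chosen so. For cyclic groups we obtain nuclear
examples, which settles the case left open in \cite{T} (see Theorem
\ref{cyclic}):

\begin{thm}\label{B}
Let $\Sigma$ be a submonoid of $\N$ which generates $\Z$, and let
$0\ne u\in\Sigma$. There is a simple unital inductive limit $A$ of subhomogeneous
$C^*$-algebras, with a unique tracial state and $K_1(A)=0$, such that
$(K_0(A),K_0(A)^+,[1])\cong(\Z,\Sigma,u)$.
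\end{thm}

Behind both theorems is a statement about universal $C^*$-algebras. Take finitely
many projections, and impose finitely many Murray--von Neumann equivalences
between direct sums of them. Assume that the equivalences can be satisfied by
non-zero projections in matrix algebras. We prove in Theorem \ref{cone} that the
positive cone in $K_0$ of the resulting universal $C^*$-algebra is generated by
the given projections. For rings the analogous statement follows from a theorem
of Bergman \cite{B}. The $C^*$-algebras in question were studied by Ara and
Goodearl \cite{AG}, who computed their $K$-groups and asked whether Bergman's
description of the projections remains valid. R\o rdam and Villadsen \cite{RV}
determined the positive cone for certain free products of matrix algebras.

As in \cite{V1}, a class is shown not to be positive by producing a family of
representations in which it has a Chern class of too high a degree.
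Characteristic classes of finite order were used for this purpose in \cite{EV}
and \cite{T}. What is new here is a supply of such families that is large enough
for every cone. Tensoring with the Hopf bundle over $\C P^{q-1}$, where $q$ is a
power of $2$, rounds the order of vanishing of the mod $2$ Chern polynomial down
to a multiple of $q$. By a principle of Gomory and Chv\'atal (see \cite{C},
\cite{BJ}), sums and iterated roundings of linear functions detect every
unsolvable system of linear equations in non-negative integers. This gives
Theorem \ref{cone} for torsion free groups, and torsion is handled by passing to
a quotient. To obtain simple algebras we use point evaluations in the manner of
\cite{V2} and \cite{D}, and we remove the surplus $K$-theory with mapping tori,
as in \cite{E} and \cite{EV}.

Let us fix some notation. We put $\N=\{0,1,2,\dots\}$, and $\K$ denotes the
compact operators. An ordered group satisfies $G=G^+-G^+$ and
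$G^+\cap-G^+=\{0\}$. It is simple if every non-zero positive element is an order
unit. We write $T(A)$ for the tracial states of $A$ and $r_A:T(A)\to SK_0(A)$ for
the restriction map. For $f\in\Aff\Delta$, the notation $f\gg0$ means that $f$ is
strictly positive. The monoid generated by a family $S$ is $\langle S\rangle$.
The unnormalized trace of a matrix is $\Tr$, and $\End(E)$ is the $C^*$-algebra
of endomorphisms of a Hermitian vector bundle $E$.

\section{Building blocks}

A \emph{presentation} $(S,R)$ consists of a finite set $S$ and a finite family
$R$ of pairs $(a,b)$ of non-zero elements of $\N^S$. Let $\Gamma$ be the quotient
of $\Z^S$ by the elements $a-b$, and let $\Gamma^+=\langle S\rangle$ be the image
of $\N^S$. A \emph{rank function} is a homomorphism $\mu:\Gamma\to\Z$ with
$\mu(s)\ge0$ for $s\in S$. It is \emph{faithful} if $\mu(s)\ge1$ for $s\in S$.
We require that every presentation has a faithful rank function.

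Let $\U=\U(S,R)$ be the universal unital $C^*$-algebra generated by orthogonal
projections $p_s$, $s\in S$, with sum $1$, and by the entries of one rectangular
matrix $v$ for each $(a,b)\in R$, subject to
$$
v^*v=p^a,\qquad vv^*=p^b .
$$
Here $p^a$ is the diagonal matrix in which $p_s$ occurs $a_s$ times. A
representation of $\U$ thus amounts to Hilbert spaces $\mathcal H_s$ and one
unitary $\mathcal H^a\to\mathcal H^b$ for each relation, where
$\mathcal H^a=\bigoplus_s\mathcal H_s^{\oplus a_s}$. A finite dimensional
representation $\pi$ has the rank function $[\pi](s)=\dim\mathcal H_s$.

\begin{lemma}\label{univ}
Let $(S,R)$ be a presentation.
\begin{itemize}
\item[(i)] $K_0(\U)\cong\Gamma$ via $[p_s]\mapsto s$. If the elements $a-b$,
$(a,b)\in R$, are linearly independent, then $K_1(\U)=0$.
\item[(ii)] Every rank function comes from a finite dimensional representation,
and two representations with the same rank function are homotopic.
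\item[(iii)] $\U$ is residually finite dimensional.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the separated graph with vertex set $S\sqcup R$ in which $(a,b)\in R$
emits two classes of edges, with $a_s$ and $b_s$ edges respectively ending at
$s$. Then $\U$ is the full corner of its $C^*$-algebra cut out by the vertices in
$S$. By \cite[Theorem 5.2]{AG} the groups $K_0$ and $K_1$ of this algebra are the
cokernel and the kernel of the map $\Z^R\to\Z^S$, $(a,b)\mapsto a-b$. This is
(i). Part (ii) holds because unitary groups of matrices are connected.

For (iii) we use the argument of Choi \cite{Ch}. Fix a representation, a vector
$\zeta$ and an integer $l$. Let $V_s$ and $W_s$ be the images under $p_s$ of the
spans of the vectors $w\zeta$, where $w$ runs through the words of length at most
$l$ and $l+1$, respectively, in the generators and their adjoints. Each $v$ maps
the subspace $V^a+v^*V^b$ of $W^a$ isometrically into $W^b$. Enlarge the $W_s$ so
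that their dimensions form a multiple of a faithful rank function, and extend
these isometries to unitaries. The resulting finite dimensional representation
agrees with the given one on $w\zeta$ for all words of length at most $l$.
\end{proof}

Suppose now that the relations are linearly independent and that $S$ has a
distinguished element $u$ for which $p_u$ is full. Put $B=p_u\U p_u$. By Morita
equivalence, Lemma \ref{univ} applies to $B$, and we identify representations and
traces of $B$ with those of $\U$. Given a finite set $J$ and unital
homomorphisms $\alpha_j,\beta_j:B\to M_{n_j}$, $j\in J$, we call
$$
D=\Bigl\{(b,(f_j))\in B\oplus\bigoplus_{j\in J}C([0,1],M_{n_j}):
f_j(0)=\alpha_j(b),\ f_j(1)=\beta_j(b)\Bigr\}
$$
a \emph{building block}. Representations and traces of $B$ will be regarded as
representations and traces of $D$. The remaining irreducible representations of
$D$ are the evaluations $e_{j,t}$ at interior points $0<t<1$. Hence $D$ is
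residually finite dimensional. Every tracial state of $D$ is a convex combination
of a tracial state of $B$ and an integral of the normalized traces of the
$e_{j,t}$.

\begin{lemma}\label{block}
Define $d:\Gamma\to\Z^J$ by $d_j=[\alpha_j]-[\beta_j]$. Then
$$
K_0(D)=\ker d,\qquad K_0(D)^+=\ker d\cap K_0(B)^+,\qquad K_1(D)=\Z^J/d(\Gamma).
$$
The class of the $j$'th basis vector in $K_1(D)$ is represented by any unitary
with $b=1$ whose determinant winds once on the $j$'th interval and zero times on
the others.
\end{lemma}

\begin{proof}
The exponential map of the extension
$0\to\bigoplus_jC_0((0,1),M_{n_j})\to D\to B\to0$ is $\pm d$, and $K_1(B)=0$. If
$p$ is a projection over $B$ with $d[p]=0$, then $\alpha_j(p)$ and $\beta_j(p)$
have the same rank. They are joined by a path of projections, so $p$ lifts to
$D$.
\end{proof}

\section{Chern classes}

In this section we construct the vector bundles which will obstruct positivity.
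Spaces are compact connected manifolds, and cohomology and Chern classes are
taken with coefficients in $\Z/2$.

For $y\in K^0(Y)$ of rank $n\in\Z$, put
$$
P_y(t)=\sum_{j\ge0}c_j(y)\,t^{n-j}\in H^*(Y)[t,t^{-1}],
$$
and let $\ord(y)$ be the least exponent which occurs in $P_y$. We have
$P_{y+z}=P_yP_z$. If $L$ is a line bundle with first Chern class $l$, then
$P_{y\otimes L}(t)=P_y(t+l)$; note that $t+l$ is invertible since $l$ is
nilpotent. If $y$ is the class of a vector bundle, then $\ord(y)\ge0$.

Fix a presentation $(S,R)$. We call $\nu:\Gamma\to\Z$ an \emph{order function}
if $\nu=\ord\circ\kappa$ for some space $Y$ and some group homomorphism
$\kappa:\Gamma\to K^0(Y)$.

\begin{lemma}\label{round}
Homomorphisms $\Gamma\to\Z$ are order functions, and sums of order functions are
order functions. If $\nu$ is an order function and $q$ is a power of $2$, then
$q\lfloor\nu/q\rfloor$ is an order function.
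\end{lemma}

\begin{proof}
For the first claim let $Y$ be a point. For the second, add the pull-backs of
$\kappa_1$ and $\kappa_2$ to $Y_1\times Y_2$. The product of the two lowest
coefficients is non-zero by the K\"unneth theorem.

For the third, let $L$ be the Hopf bundle over $\C P^{q-1}$ and consider
$\kappa(x)\otimes L$ over $Y\times\C P^{q-1}$. The cohomology ring of this space
is $H^*(Y)[l]/(l^q)$, and so $(t+l)^q=t^q$. Write
$P_{\kappa(x)}(t)=\sum_{k\in\Z}t^{qk}A_k(t)$, where each $A_k$ is a polynomial of
degree less than $q$. Then
$$
P_{\kappa(x)\otimes L}(t)=\sum_{k\in\Z}t^{qk}A_k(t+l).
$$
The polynomial $A_k(t+l)$ has degree less than $q$ in $t$, and its constant term
$A_k(l)$ is non-zero whenever $A_k\ne0$. The least $k$ with $A_k\neq0$ is
$\lfloor\nu(x)/q\rfloor$.
\end{proof}

For example, $\nu(x)=6\lfloor x/2\rfloor-2x$ is an order function on $\Z$ which
is negative at $1$ and non-negative at $2$ and $3$. The next lemma is a dyadic
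form of Chv\'atal's theorem \cite{C}, and we include a proof.

\begin{lemma}\label{sep}
Assume that $\Gamma$ is torsion free, and let $\xi\in\Gamma\setminus\Gamma^+$.
There is an order function $\nu$ with $\nu(\xi)<0$ and $\nu(s)\ge0$ for all
$s\in S$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the set of functions $2^{-k}\nu$, where $\nu$ is an order
function and $k\in\N$. By Lemma \ref{round}, $\mathcal F$ is closed under sums,
under positive dyadic multiples, and under $f\mapsto\lfloor f\rfloor$. Let
$\mathcal C\subseteq\R^S\times\R$ be the closure of the set of pairs $(c,\gamma)$
for which some $f\in\mathcal F$ satisfies
$$
f(s)\ge c_s\quad(s\in S),\qquad f(\xi)\le\gamma .
$$
Then $\mathcal C$ is a closed convex cone containing $(0,1)$. Let $\lambda$ be a
faithful rank function. We claim that
\begin{equation}\label{cut}
(c,\gamma)\in\mathcal C,\quad c\in\Z^S\quad\Longrightarrow\quad
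(c,\lfloor\gamma\rfloor)\in\mathcal C .
\end{equation}
Indeed, for dyadic $\epsilon>0$ choose $f\in\mathcal F$ with
$f(s)\ge c_s-\epsilon$ and $f(\xi)\le\gamma+\epsilon$. Then
$g=\lfloor f+\epsilon\lambda\rfloor$ satisfies $g(s)\ge c_s$, and
$g(\xi)\le\lfloor\gamma\rfloor$ if $\epsilon$ is small.

Put
$$
Q=\{n\in\R^S:c\cdot n\le\gamma\text{ for all }(c,\gamma)\in\mathcal C\}.
$$
Taking $f=0$ and $f\in\operatorname{Hom}(\Gamma,\Z)$ shows that every $n\in Q$
satisfies $n\ge0$ and $\sum_sn_ss=\xi$ in $\Gamma\otimes\R$. Applying $\lambda$,
we see that $Q$ is compact. As $\Gamma$ is torsion free and $\xi\notin\Gamma^+$,
the set $Q$ has no integer point.

Suppose that $Q$ is not empty, and put $m(c)=\max_{n\in Q}c\cdot n$ for
$c\in\Z^S$. Then $(c,m(c))\in\mathcal C$. Otherwise separation gives $(n,\theta)$
with $c'\cdot n\le\gamma\theta$ for all $(c',\gamma)\in\mathcal C$ and
$c\cdot n>m(c)\theta$. Here $\theta\ge0$. If $\theta>0$ then $n/\theta\in Q$, and
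if $\theta=0$ then $Q+n\subseteq Q$, so that $n=0$. Both are impossible. It now
follows from (\ref{cut}) that $m(c)$ is an integer.

Let $n$ be a point of $Q$ of maximal Euclidean norm. It is the only point of $Q$
at which the scalar product with $n$ is maximal. Choose $c_k\in\Z^S$ with
$c_k/k\to n$. For fixed $c\in\Z^S$, the points of $Q$ at which $c_k$ and $c_k+c$
are maximal converge to $n$. Hence the integers $m(c_k+c)-m(c_k)$ converge to
$c\cdot n$. So $n$ is an integer point, a contradiction.

Thus $Q$ is empty. Then $(0,-1)\in\mathcal C$, since otherwise separation gives
$(n,\theta)$ with $\theta>0$ and $n/\theta\in Q$. For small dyadic $\epsilon>0$
take $f\in\mathcal F$ with $f(s)\ge-\epsilon$ and $f(\xi)\le-1+\epsilon$. A
positive multiple of $f+\epsilon\lambda$ is the required order function.
\end{proof}

Chern classes do not decide whether a $K$-theory class is a vector bundle. They
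do so after a change of base which loses no cohomology.

\begin{lemma}\label{embed}
Let $E$ and $F$ be vector bundles over $Y$ such that $P_E$ divides $P_F$ in
$H^*(Y)[t]$. There is a map $Y'\to Y$, injective on cohomology, such that the
pull-back of $E$ embeds in the pull-back of $F$.
\end{lemma}

\begin{proof}
We use induction on the rank of $E$. After passing to the projective bundle of
$E$ we may assume that $E=L\oplus E_1$, where $L$ is a line bundle with first
Chern class $l$. The Euler class of $L^*\otimes F$ is $P_F(-l)$, which is zero
since $t+l$ divides $P_F$. By the Gysin sequence, the projection of the sphere
bundle of $L^*\otimes F$ is injective on cohomology. Over this sphere bundle we
have $F\cong L\oplus F_1$. Cancelling the monic factor $t+l$ shows that $P_{E_1}$
divides $P_{F_1}$.
\end{proof}

\begin{prop}\label{family}
Assume that $\Gamma$ is torsion free, and let $\xi\in\Gamma\setminus\Gamma^+$.
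There are a space $Y$, a homomorphism $\kappa:\Gamma\to K^0(Y)$ and vector
bundles $E_s$ over $Y$ such that $\ord\kappa(\xi)<0$, such that
$[E_s]=\kappa(s)$ for $s\in S$, and such that $E^a\cong E^b$ for $(a,b)\in R$.
\end{prop}

\begin{proof}
Let $\kappa$ give the order function of Lemma \ref{sep}. Pulling back along a map
which is injective on cohomology does not change $\ord\circ\kappa$. Write
$\kappa(s)=[F]-[\C^k]$. Since $P_{\kappa(s)}$ is a polynomial, $t^k$ divides
$P_F$. By Lemma \ref{embed} we may assume that $\C^k$ embeds in $F$, and we let
$E_s$ be its complement. Do this for each $s$. If $(a,b)\in R$, then $E^a$ and
$E^b$ have the same class, and hence the same rank and the same polynomial. One
more application of Lemma \ref{embed} for each relation makes them isomorphic.
\end{proof}

\section{The positive cone}

We can now compute the order on $K_0(\U)$. The following lemma will take care of
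torsion.

\begin{lemma}\label{lift}
Let $I$ be an ideal in a separable $C^*$-algebra $C$, and assume that $I$ is
generated by a projection. If $K_0(C)\to K_0(C/I)$ is surjective, then it maps
$K_0(C)^+$ onto $K_0(C/I)^+$.
\end{lemma}

\begin{proof}
We may assume that $C$ is stable, with $I$ stably isomorphic to a unital algebra.
By Brown's theorem \cite{Br}, $I$ then has an approximate unit of projections.
Let $p\in C/I$ be a projection with a self-adjoint lift $y\in C$. Since $[p]$
lifts, there is a $k$ such that $p\oplus1_k\oplus0$ is homotopic to the image of
a projection over the unitization of $C$. Hence it lifts to a projection
$$
P=(y\oplus1_k\oplus0)+x,
$$
where $x$ is a self-adjoint matrix over $I$. Choose a projection $e\in I$ which
is almost a unit for the entries of $x$, and put $z=0\oplus(1-e)1_k\oplus0$. Then
$Pz-z=xz$ is small. So $P-z$ is a self-adjoint matrix over $C$ which is almost a
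projection and which lifts $p\oplus0$. Functional calculus gives a projection
lifting $p\oplus0$.
\end{proof}

\begin{thm}\label{cone}
For every presentation $(S,R)$ we have $K_0(\U)^+=\Gamma^+$.
\end{thm}

\begin{proof}
Clearly $\Gamma^+\subseteq K_0(\U)^+$. Suppose first that $\Gamma$ is torsion
free, and let $\xi\notin\Gamma^+$. The bundles and isomorphisms of Proposition
\ref{family}, made unitary, define a homomorphism
$\U\to\End(\bigoplus_sE_s)$ which induces $\kappa$ on $K_0$. Since $\kappa(\xi)$
is not the class of a vector bundle, $\xi$ is not positive.

In general, introduce two new generators $e$ and $f$ for each relation $(a,b)$,
and replace that relation by $(a+e,b+f)$. This gives a presentation
$(\widetilde S,\widetilde R)$, because a faithful rank function extends with the
value $1$ on the new generators. Its group $\widetilde\Gamma$ is free, since each
relation just expresses one generator $f$ in terms of the others. The algebra
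$\U$ is the quotient of $\U(\widetilde S,\widetilde R)$ by the ideal generated by
the sum of the new projections. The induced map $\widetilde\Gamma\to\Gamma$ is
surjective and kills the new generators. By Lemma \ref{lift} and the torsion free
case, $K_0(\U)^+$ is the image of $\widetilde\Gamma^+$, which is $\Gamma^+$.
\end{proof}

\section{Connecting maps}

From now on let $G$, $u$, $H$, $\Delta$ and $r$ be as in Theorem \ref{A}. Define
$\rho:G\to\Aff\Delta$ by $\rho(x)(\delta)=r(\delta)(x)$. Non-zero positive
elements $x$ satisfy $\rho(x)\gg0$. Conversely, if $\rho(x)\gg0$, then all states
are strictly positive on $x$, so that $kx\ge u$ for some $k\geq1$
\cite[Theorem 4.12]{G}.

Point evaluations have to be supported by small projections, and $G$ need not
contain any. We therefore work in groups $G\oplus\Lambda$, where $\Lambda$ is
free abelian and $\rho$ has been extended to $G\oplus\Lambda$. A finite family
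$S$ in $G\oplus\Lambda$ is \emph{admissible} if $\rho(s)\gg0$ for $s\in S$ and
$$
\langle S\rangle\cap G\subseteq G^+ .
$$

\begin{lemma}\label{adm}
An admissible family stays admissible when we adjoin
\begin{itemize}
\item[(i)] a non-zero element of $G^+$, or
\item[(ii)] $ku+z$, where $z\in G\oplus\Lambda$ and $k$ is sufficiently large, or
\item[(iii)] $kz$ or $kz-u$, where $\rho(z)\gg0$ and $k$ is sufficiently large.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is clear. Let $T$ be a finite family with $\rho(t)\gg0$ for $t\in T$. We
claim that only finitely many elements of $\langle T\rangle\cap G$ lie outside
$G^+$. The set of $n\in\N^T$ with $\sum_tn_tt\in G$ is the intersection of $\N^T$
with a subgroup, so it is a finitely generated monoid by Dickson's lemma. Hence
$\langle T\rangle\cap G$ is generated by finitely many elements $g_i$ with
$\rho(g_i)\gg0$. Choose $l$ with $lg_i\ge u$ for all $i$. Choose $c$ with
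$\sum_in_ig_i\ge-cu$ whenever $0\le n_i<l$ for all $i$. Then $\sum_in_ig_i\ge0$
as soon as $\sum_i\lfloor n_i/l\rfloor\ge c$. This proves the claim.

Let $S$ be admissible. For (ii) put $T=S\cup\{u,k_0u+z\}$, and for (iii) put
$T=S\cup\{z,k_0z-u\}$, with $k_0$ so large that $\rho\gg0$ on $T$. For $k\ge k_0$
the new element lies in $\langle T\rangle$. For large $k$ its image under $\rho$
is strictly larger than that of each of the finitely many exceptions, and the
same is true of every sum in which it occurs.
\end{proof}

A \emph{stage} consists of the following data.
\begin{itemize}
\item A finite set $J$, a homomorphism $h:\Z^J\to H$ with kernel $\Lambda$, and
an extension of $\rho$ to $G\oplus\Lambda$.
\item An admissible family $S$, with $u$ as a distinguished member, which
generates a subgroup of the form $\Gamma=G_0\oplus\Lambda$ with $G_0\subseteq G$.
\item Relations $R$ whose differences form a basis for the kernel of
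$\Z^S\to\Gamma$, such that $p_u$ is full in $\U(S,R)$.
\item A building block $D$ over $B=p_u\U(S,R)p_u$ for which $d$ is the projection
$\Gamma\to\Lambda\subseteq\Z^J$.
\end{itemize}
A faithful rank function exists automatically: approximate
$\rho(\cdot)(\delta)$, for some $\delta\in\Delta$, by a rational functional. By
Lemma \ref{block} and Theorem \ref{cone},
\begin{equation}\label{KD}
K_0(D)=G_0,\qquad K_0(D)^+=\langle S\rangle\cap G\subseteq G^+,\qquad
K_1(D)=h(\Z^J).
\end{equation}

\begin{prop}\label{step}
Let a stage be given, together with $0<\epsilon<1$, a finite set $F\subseteq D$,
and elements $0\neq x\in G^+$, $y\in H$ and $f\in\Aff\Delta$. There is a second
stage, denoted by primes, such that $J\subseteq J'$, the maps $h$ and $\rho$ are
extended, and
$$
\Gamma\subseteq\Gamma',\qquad x\in S',\qquad y\in h'(\Z^{J'}),\qquad
f\in\rho(\Gamma').
$$
Moreover, there are an injective unital homomorphism $\varphi:D\to D'$ and a
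continuous affine map $\Theta:\Delta\to T(B)$ with the following properties.
\begin{itemize}
\item[(i)] $\varphi$ induces the inclusion maps on $K_0$ and $K_1$.
\item[(ii)] $\|\pi(\varphi(a))\|\ge\|a\|-\epsilon$ for $a\in F$ and every
irreducible representation $\pi$ of $D'$.
\item[(iii)] $\Theta(\delta)$ induces $\rho(\cdot)(\delta)$ on $\Gamma$. If
$\tau\in T(B')$ induces $\rho(\cdot)(\delta)$ on $\Gamma'$, then
$\|\tau\circ\varphi-\Theta(\delta)\|\le2\epsilon$.
\item[(iv)] For every $\tau\in T(D')$ there is a $\delta\in\Delta$ with
$\|\tau\circ\varphi-\Theta(\delta)\|\le6\epsilon$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Point evaluations.} Choose a non-zero finite dimensional representation
$\sigma_0$ of $D$ with $\|\sigma_0(a)\|\ge\|a\|-\epsilon$ for $a\in F$. Sliding
each of its summands $e_{j,t}$ to $t=0$ gives a representation of $B$. Call its
rank function $\mu_0$.

With the strict ordering, $\Aff\Delta$ is a dimension group, and hence a directed
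limit of simplicial groups \cite{EHS}. The finitely many positive elements
$\rho(s)$, and the relations between them, come from one of these groups. So
there are non-zero rank functions $\mu_1,\dots,\mu_m$ and functions $g_i\gg0$ in
$\Aff\Delta$ such that
$$
\rho(z)=\sum_{i=1}^m\mu_i(z)g_i,\qquad z\in\Gamma .
$$
Choose representations $\sigma_i$ of $B$ with $[\sigma_i]=\mu_i$, and put
$$
\Theta(\delta)=\sum_{i=1}^mg_i(\delta)\Tr\circ\,\sigma_i .
$$
This is a tracial state of $B$ which induces $\rho(\cdot)(\delta)$ on $\Gamma$.

\emph{The new presentation.} Add basis vectors $\ell_0,\dots,\ell_m$ to $\Z^J$
and let $h$ vanish on them. Put $\rho(\ell_i)=(1-\epsilon)g_i$ for $i\ge1$. Let
$\rho(\ell_0)$ be a constant $\eta>0$ with $\epsilon\rho(s)-\eta\mu_0(s)\gg0$ for
$s\in S$. Define
$$
\iota(z)=z-\sum_{i=0}^m\mu_i(z)\ell_i,\qquad z\in\Gamma ,
$$
so that $\rho(\iota(z))=\epsilon\rho(z)-\eta\mu_0(z)$. Consider the family
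consisting of the $\iota(s)$, $s\in S$, and the $\ell_i$. It generates
$\Gamma\oplus\Z^{m+1}$, and $R$ is a basis for its relations. It is admissible,
for if $\sum_sa_s\iota(s)+\sum_ib_i\ell_i$ lies in $G$, then its
$\ell_i$-components vanish and it equals $\sum_sa_ss$.

We now adjoin further elements one at a time, using Lemma \ref{adm}. Each time,
the new group of relations modulo the old one embeds in $\Z$. So the basis can be
extended by adding at most one relation, and any relation in which the new
element has coefficient $1$ will do. The integer $k$ is chosen large enough in
each instance.
\begin{itemize}
\item[(a)] Adjoin $u$, as the new distinguished member, with the relation
$u=\iota(u)+\sum_{i=0}^m\mu_i(u)\ell_i$. Then adjoin $x$.
\item[(b)] Add a basis vector which $h$ sends to $y$. The kernel of $h$ either
stays the same or gains a direct summand $\Z\gamma$. In the second case put
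$\rho(\gamma)=0$ and adjoin $ku+\gamma$.
\item[(c)] Add a basis vector $\gamma'$ with $h(\gamma')=0$ and
$\rho(\gamma')=f$, and adjoin $ku+\gamma'$.
\item[(d)] The set $Z=\{(\rho(\ell_i)(\delta))_{i=1}^m:\delta\in\Delta\}$ is
compact and convex. Choose finitely many affine functions $c_0+\sum_ic_it_i$ with
integer coefficients, strictly positive on $Z$, such that every point at which
they are all non-negative is within $\epsilon$ of $Z$ in the norm
$\sum_i\mu_i(u)|t_i|$. For each of them adjoin $k(c_0u+\sum_ic_i\ell_i)$.
\item[(e)] Adjoin $z=k\ell_0-u$, with the relation $z+u=k\ell_0$.
\item[(f)] Let $w$ be the sum of all members so far. Adjoin $z=ku-w$, with the
relation $z+w=ku$.
\end{itemize}
This defines $J'$, $h'$, $S'$ and $R'$. By (f) and (e), both $p_u$ and
$p_{\ell_0}$ are full in $\U'=\U(S',R')$. By (d), for every state $\omega$ of
$(\Gamma',\Gamma'^+,u)$ there is a $\delta\in\Delta$ such that
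\begin{equation}\label{near}
\sum_{i=1}^m\mu_i(u)\,\bigl|\omega(\ell_i)-(1-\epsilon)g_i(\delta)\bigr|
\le\epsilon .
\end{equation}

\emph{The map into $B'$.} Since $R'$ contains a copy of $R$, there is a
homomorphism $\U\to\U'$, also denoted by $\iota$, with $p_s\mapsto p_{\iota(s)}$.
Fix a faithful rank function $\lambda$ on $\Gamma'$. Any finite dimensional
representation of $\U$ is a summand of one with rank function
$k\lambda\circ\iota$, for large $k$. The latter extends to $\U'$, because the
unitaries for the new relations can be chosen freely. So $\iota$ is injective by
Lemma \ref{univ}(iii).

Let $v$ be the matrix belonging to the relation in (a). Conjugation by $v$ turns
$$
a=(b,(f_j))\ \longmapsto\ \iota(b)\oplus\bigoplus_{i=0}^m\sigma_i(a)\otimes p_{\ell_i}
$$
into a unital homomorphism $\psi:D\to B'$. Let $\pi$ be a finite dimensional
representation of $B'$. Sliding the interior points of $\sigma_0$ to $t=0$
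deforms $\pi\circ\psi$ into a representation of $B$ with rank function
\begin{equation}\label{rank}
[\pi]\circ\iota+\sum_{i=0}^m[\pi](\ell_i)\,\mu_i=[\pi]|_\Gamma .
\end{equation}

\emph{The new building block.} Let $d':\Gamma'\to\Z^{J'}$ be the projection onto
$\Lambda'$. Then $d'_j|_\Gamma$ equals $d_j$ for $j\in J$, and it is zero for
$j\notin J$. Let $\pi_0$ be a representation of $B'$ with rank function
$\lambda$. Note that $\lambda|_\Gamma$ is faithful. Choose $k\geq1$ so large that
$k\lambda+d'_j$ is a rank function on $\Gamma'$ for $j\in J'$, and
$(k\lambda+d'_j)|_\Gamma-[\alpha_j]$ is a rank function on $\Gamma$ for
$j\in J$. Let $\pi_j$ be a representation of $B'$ with rank function
$k\lambda+d'_j$.

We join $\pi_j\circ\psi$ to $\pi_0^{\oplus k}\circ\psi$ by a path of
representations of $D$. First deform both into representations of $B$, as in
(\ref{rank}). If $j\notin J$, these have the same rank function, and Lemma
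\ref{univ}(ii) joins them through representations of $B$. If $j\in J$, they are
homotopic through representations of $B$ to $\alpha_j\oplus\theta$ and
$\beta_j\oplus\theta$, where $\theta$ has rank function
$(k\lambda+d'_j)|_\Gamma-[\alpha_j]$. We join these by $e_{j,t}\oplus\theta$,
$0\le t\le1$.

Choose an integer $N\ge k/\epsilon$ and put
$$
\alpha'_j=\pi_j\oplus\pi_0^{\oplus N},\qquad
\beta'_j=\pi_0^{\oplus k}\oplus\pi_0^{\oplus N}.
$$
This defines $D'$ and completes the second stage. Add the constant summand
$\pi_0^{\oplus N}\circ\psi$ to each of our paths. Together with $\psi$, the paths
define a unital homomorphism $\varphi:D\to D'$. It is injective, since $\iota$ is
injective and every $e_{j,t}$ occurs along a path.

\emph{Verification.} On $K_0(D)$ the representation $\sigma_0$ induces $\mu_0$.
Hence $\psi_*(z)=\iota(z)+\sum_i\mu_i(z)\ell_i=z$ for $z\in K_0(D)$. Represent
the $j$'th generator of $K_1(D)$ by a unitary which differs from $1$ only on a
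part of the $j$'th interval lying to the right of all interior points of
$\sigma_0$. Its image under $\psi$ is $1$. Along our paths it differs from $1$
only while $e_{j,t}$ runs through the interval, and this happens exactly once, on
the $j$'th path. This proves (i).

The composition of $\varphi$ with any irreducible representation of $D'$ contains
$\sigma_0$. For representations of $B'$ this holds because $p_{\ell_0}$ is full.
At interior points it holds because $\lambda(\ell_0)\geq1$. This proves (ii).

Let $\tau\in T(B')$ induce the state $\omega$ on $\Gamma'$. By the definition of
$\psi$,
\begin{equation}\label{trace}
\tau\circ\varphi=\sum_{i=1}^m\omega(\ell_i)\Tr\circ\,\sigma_i+\chi ,
\end{equation}
where $\chi$ is positive with $\|\chi\|=1-\sum_{i=1}^m\mu_i(u)\omega(\ell_i)$. If
$\omega=\rho(\cdot)(\delta)$, then the sum in (\ref{trace}) is
$(1-\epsilon)\Theta(\delta)$ and $\|\chi\|=\epsilon$. This proves (iii). For
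general $\omega$ choose $\delta$ as in (\ref{near}). Then $\|\chi\|\le2\epsilon$
and $\|\tau\circ\varphi-\Theta(\delta)\|\le4\epsilon$. Finally, at an interior
point of $D'$ the summand $\pi_0^{\oplus N}\circ\psi$ takes up the proportion
$N/(N+k)\ge1-\epsilon$ of the dimension. So for every $\tau\in T(D')$ there is a
$\tau'\in T(B')$ with $\|\tau\circ\varphi-\tau'\circ\varphi\|\le2\epsilon$. This
proves (iv).
\end{proof}

\section{Range of the invariant}

It remains to iterate Proposition \ref{step}.

\begin{thm}\label{main}
There are a simple separable unital quasidiagonal $C^*$-algebra $A$,
identifications $(K_0(A),K_0(A)^+,[1])=(G,G^+,u)$ and $K_1(A)=H$, and an affine
homeomorphism $\Theta:\Delta\to T(A)$ such that $r_A\circ\Theta=r$.
\end{thm}

\begin{proof}
Let $(x_n)$ run through $G^+\setminus\{0\}$, let $(y_n)$ run through $H$, and let
$(f_n)$ be dense in $\Aff\Delta$. Start with the stage $S=\{u\}$,
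$R=J=\emptyset$, for which $D_1=B_1=\C$.

Suppose that the $n$'th stage has been constructed, with $f_i\in\rho(\Gamma_n)$
for $i<n$. For each $i<n$ choose $\gamma\in\Gamma_n$ with $\rho(\gamma)=f_i$, and
a self-adjoint $a_{n,i}\in D_n$ such that $\tau(a_{n,i})=\tau_*(\gamma)$ for all
$\tau\in T(B_n)$. Choose $\epsilon_n>0$ with $\epsilon_n\le\epsilon_{n-1}/2$,
where $\epsilon_0=1$, and with $\epsilon_n\|a_{n,i}\|\le2^{-n}$ for $i<n$. Choose
a finite set $F_n\subseteq D_n$ which contains the images of the first $n$ terms
of a fixed dense sequence in each of $D_1,\dots,D_n$. Proposition \ref{step},
applied to $\epsilon_n$, $F_n$, $x_n$, $y_n$ and $f_n$, gives the next stage,
together with $\varphi_n:D_n\to D_{n+1}$ and $\Theta_n:\Delta\to T(B_n)$.

Let $A$ be the inductive limit, and regard each $D_n$ as a subalgebra of $A$. As
the closure of an increasing union of residually finite dimensional algebras, $A$
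is quasidiagonal. By Proposition \ref{step}(ii), every unital representation of
$A$ is isometric on a dense subset. So $A$ is simple. By (\ref{KD}) and
Proposition \ref{step}(i), the ordered $K_0$-group of $A$ is $(G,G^+,u)$ and
$K_1(A)=H$.

By Proposition \ref{step}(iii) we have
$\|\Theta_{n+1}(\delta)|_{D_n}-\Theta_n(\delta)\|\le2\epsilon_n$. Hence the
$\Theta_n$ converge to a continuous affine map $\Theta:\Delta\to T(A)$, and
\begin{equation}\label{limit}
\|\Theta(\delta)|_{D_n}-\Theta_n(\delta)\|\le4\epsilon_n .
\end{equation}
Each $\Theta_n(\delta)$ induces $r(\delta)$ on $K_0(D_n)$, so
$r_A\circ\Theta=r$.

Let $\tau\in T(A)$. By Proposition \ref{step}(iv) and (\ref{limit}), there are
$\delta_n\in\Delta$ such that $\tau$ and $\Theta(\delta_n)$ differ by at most
$10\epsilon_n$ in norm on $D_n$. So $\tau$ lies in the closure of the compact set
$\Theta(\Delta)$, and $\Theta$ is surjective. Finally,
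$\Theta_n(\delta)(a_{n,i})=f_i(\delta)$, and so (\ref{limit}) gives
$$
f_i(\delta)=\lim_{n\to\infty}\Theta(\delta)(a_{n,i}).
$$
Since the $f_i$ separate the points of $\Delta$, the map $\Theta$ is injective.
\end{proof}

\section{Cyclic $K_0$-groups}

When the group is $\Z$, finitely many families of representations detect all
elements outside the positive cone. The universal algebras can then be replaced
by homogeneous ones. The mapping tori below are modelled on those of \cite{EV}.
In this section manifolds may be disconnected.

Let $\Sigma$ and $u$ be as in Theorem \ref{B}. The monoid $\Sigma$ is finitely
generated, and the set $\N\setminus\Sigma$ of its \emph{gaps} is finite. Apply
Proposition \ref{family} to a presentation of $(\Z,\Sigma)$ and to each gap. Take
the disjoint union of the resulting spaces and of a point carrying the class $1$.
We obtain a compact manifold $X$ and a class $\kappa\in K^0(X)$ such that
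\begin{equation}\label{pair}
\begin{gathered}
n\kappa\text{ is the class of a vector bundle if }n\in\Sigma,\\
\ord(n\kappa)<0\text{ on some component of }X\text{ if }n\text{ is a gap.}
\end{gathered}
\end{equation}

Given such a pair $(X,\kappa)$, choose bundles with $[E]=u\kappa$ and
$[V_+]-[V_-]=\kappa$. For an integer $p\ge1$ put
$$
B=M_{pu}\oplus M_{(p+1)u}\oplus\End(E),
$$
and denote the three coordinate maps by $e_0$, $e_1$ and $b$. Let
$\theta=(e_0\oplus e_1)^{\oplus N}$. Define homomorphisms from $B$ to
$\K\oplus C(X,\K)$ by
\begin{align*}
\alpha&=\bigl(e_0^{\oplus(p+1)}\oplus\theta,\ \
b\oplus(e_0\otimes V_+)\oplus(e_1\otimes V_-)\oplus\theta\bigr),\\
\beta&=\bigl(e_1^{\oplus p}\oplus\theta,\ \
(e_1\otimes V_+)\oplus(e_0\otimes V_-)\oplus\theta\bigr).
\end{align*}
The bundles $\alpha(1)$ and $\beta(1)$ have the same class, so they are
isomorphic for large $N$. After choosing an isomorphism we regard $\alpha$ and
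$\beta$ as unital maps into $C=\End(\alpha(1))$. Put
$$
D=\{(z,f)\in B\oplus C([0,1],C):f(0)=\alpha(z),\ f(1)=\beta(z)\}.
$$
This algebra is subhomogeneous. The map $\alpha_*-\beta_*$ is an isomorphism on
$K_1$. On $K_0(B)=\Z\oplus\Z\oplus K^0(X)$ it is the surjection
$$
(n_0,n_1,y)\longmapsto\bigl((p+1)n_0-pn_1,\ y-(n_1-n_0)\kappa\bigr).
$$
Hence $K_1(D)=0$ and $K_0(D)=\Z g$, where $g=(p,p+1,\kappa)$, and $[1]=ug$. By
(\ref{pair}), $ng$ is positive only if $n\in\Sigma$.

\begin{lemma}\label{homotopy}
Let $X'\to X$ be a map of compact manifolds. Consider the homomorphisms
$D\to C(X',\K)$ which are direct sums of pull-backs of $b$ and of maps
$\sigma\otimes W$, where $\sigma$ is a finite dimensional representation of $D$
and $W$ is a bundle over $X'$. If two of them agree on $g$, then they become
homotopic after $(e_0\oplus e_1)^{\oplus M}$ is added to both, for some $M$.
\end{lemma}

\begin{proof}
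Write $\approx$ for the relation in the conclusion. Call a map
\emph{elementary} if it has the form $(e_0\otimes W_0)\oplus(e_1\otimes W_1)$. An
elementary map is a summand of $(e_0\oplus e_1)^{\oplus M}$ for some $M$, so
elementary summands can be cancelled in $\approx$.

The path $f$ in the definition of $D$ shows that
$e_0^{\oplus(p+1)}\otimes W\approx e_1^{\oplus p}\otimes W$ for every $W$. It
also shows that $b\oplus\chi\approx\chi'$ for some elementary $\chi$ and $\chi'$.
Every finite dimensional representation of $D$ is homotopic to a direct sum of
copies of $e_0$, $e_1$ and point evaluations of $b$. So each map $\pi$ under
consideration satisfies $\pi\oplus\chi\approx\chi'$ for some elementary $\chi$
and $\chi'$. It therefore suffices to treat two elementary maps.

Let these be given by $(W_0,W_1)$ and $(W_0',W_1')$, and put
$y_i=[W_i]-[W_i']$. By assumption $py_0+(p+1)y_1=0$. Write
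$y_0+y_1=[T_+]-[T_-]$. Then $y_0=(p+1)([T_+]-[T_-])$ and
$y_1=-p([T_+]-[T_-])$. Hence the two maps become $\approx$-equivalent when we add
$$
(e_0^{\oplus(p+1)}\otimes T_-)\oplus(e_1^{\oplus p}\otimes T_+)
\quad\text{and}\quad
(e_0^{\oplus(p+1)}\otimes T_+)\oplus(e_1^{\oplus p}\otimes T_-)
$$
to them, respectively. These two summands are elementary and
$\approx$-equivalent, so they cancel.
\end{proof}

\begin{thm}\label{cyclic}
There is a simple unital inductive limit $A$ of algebras $D$ as above, with a
unique tracial state, such that $(K_0(A),K_0(A)^+,[1])\cong(\Z,\Sigma,u)$ and
$K_1(A)=0$.
\end{thm}

\begin{proof}
For the first algebra we take $N$ so large that $ng$ is positive for each
generator $n$ of $\Sigma$. This is possible because $ng$ is represented by a
projection over $B$, and for large $N$ its images under $\alpha$ and $\beta$ are
isomorphic bundles, so that the projection lifts to $D$.

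Suppose that $D$, a finite set $F\subseteq D$ and $\epsilon>0$ are given. Choose
a non-zero finite dimensional representation $\sigma$ of $D$ with
$\|\sigma(a)\|\ge\|a\|-\epsilon$ for $a\in F$, and put $k=\sigma_*(g)\geq1$.
Replacing $\sigma$ by a multiple, we may assume that $p+1$ and the rank of
$\kappa$ are smaller than $\epsilon k$. Choose $K\geq1$ with $K\ge nk$ for every
gap $n$, let $L$ be the Hopf bundle over $\C P^K$, and put
$$
X'=X\times\C P^K,\qquad\kappa'=\kappa+k[L],\qquad E'=E\oplus L^{\oplus ku},
\qquad p'=p+k .
$$
If $n$ is a gap, then $P_{nk[L]}=(t+l)^{nk}$ has a non-zero constant term, so
$\ord(n\kappa')=\ord(n\kappa)$ on each component. Thus $(X',\kappa')$ satisfies
(\ref{pair}). Define a unital homomorphism $\psi:D\to B'$ by
$$
\psi=\bigl(e_0\oplus\sigma,\ e_1\oplus\sigma,\ b\oplus(\sigma\otimes L)\bigr).
$$
Then $\psi_*(g)=g'$. Hence $\alpha'\circ\psi$ and $\beta'\circ\psi$ agree on $g$,
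and Lemma \ref{homotopy} applies to both of their components. Note that
$$
\theta'\circ\psi=(e_0\oplus e_1)^{\oplus N'}\oplus\sigma^{\oplus2N'}.
$$
So for large $N'$ there is a homotopy from $\alpha'\circ\psi$ to
$\beta'\circ\psi$ which is constant on the summand $\sigma^{\oplus2N'}$. The
images of the unit along this homotopy form a path of projections. Trivializing
this path gives an isomorphism between $\alpha'(1)$ and $\beta'(1)$, which we use
to define $D'$. Then $\psi$ and the homotopy define a unital homomorphism
$\varphi:D\to D'$ with $\varphi_*(g)=g'$. If $N'$ is large enough, the
composition of $\varphi$ with any irreducible representation of $D'$ contains a
multiple of $\sigma$ which takes up at least the proportion $1-\epsilon$ of the
dimension.

Iterate this construction with $\epsilon\to0$, and with finite sets chosen as in
the proof of Theorem \ref{main}. The limit $A$ is simple for the same reason as
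there. Every tracial state of $A$ is within $2\epsilon$ of the normalized trace
of $\sigma$ on $D$, so $A$ has a unique tracial state. We have $K_0(A)=\Z g$,
$[1]=ug$ and $K_1(A)=0$. The elements $ng$ with $n\in\Sigma$ are positive already
in the first algebra, and no other multiple of $g$ is positive in any of the
algebras.
\end{proof}

We end by comparing the two constructions. In Theorem \ref{cyclic} the family
$(X,\kappa)$ is chosen once and is afterwards only twisted by line bundles. This
is what keeps the algebras subhomogeneous. In Theorem \ref{main} the cone need
not be finitely generated, and each new positive element may call for a new order
function. We provide these through representations of $\U$ of unbounded
dimension. Whether every simple ordered group is the $K_0$-group of a simple
\emph{nuclear} $C^*$-algebra remains open.

\begin{thebibliography}{99}

\bibitem{AG}
P.~Ara and K.~R. Goodearl, \emph{$C^*$-algebras of separated graphs}, J. Funct.
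Anal. \textbf{261} (2011), 2540--2568.

\bibitem{B}
G.~M. Bergman, \emph{Coproducts and some universal ring constructions}, Trans.
Amer. Math. Soc. \textbf{200} (1974), 33--88.

\bibitem{BR}
B.~Blackadar and M.~R{\o}rdam, \emph{Extending states on preordered semigroups
and the existence of quasitraces on $C^*$-algebras}, J. Algebra \textbf{152}
(1992), 240--247.

\bibitem{BJ}
C.~E. Blair and R.~G. Jeroslow, \emph{The value function of an integer program},
Math. Programming \textbf{23} (1982), 237--273.

\bibitem{Br}
L.~G. Brown, \emph{Stable isomorphism of hereditary subalgebras of
$C^*$-algebras}, Pacific J. Math. \textbf{71} (1977), 335--348.

\bibitem{CGSTW}
J.~R. Carri\'on, J.~Gabe, C.~Schafhauser, A.~Tikuisis, and S.~White,
\emph{Classifying $^*$-homomorphisms I: Unital simple nuclear $C^*$-algebras},
arXiv:2307.06480.

\bibitem{Ch}
M.-D. Choi, \emph{The full $C^*$-algebra of the free group on two generators},
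Pacific J. Math. \textbf{87} (1980), 41--48.

\bibitem{C}
V.~Chv\'atal, \emph{Edmonds polytopes and a hierarchy of combinatorial problems},
Discrete Math. \textbf{4} (1973), 305--337.

\bibitem{D}
M.~Dadarlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math.
\textbf{122} (2000), 581--597.

\bibitem{EHS}
E.~G. Effros, D.~E. Handelman, and C.-L. Shen, \emph{Dimension groups and their
affine representations}, Amer. J. Math. \textbf{102} (1980), 385--407.

\bibitem{E}
G.~A. Elliott, \emph{An invariant for simple $C^*$-algebras}, Canadian
Mathematical Society 1945--1995, Vol.~3, Canadian Math. Soc., Ottawa, 1996,
61--90.

\bibitem{EV}
G.~A. Elliott and J.~Villadsen, \emph{Perforated ordered $K_0$-groups}, Canad. J.
Math. \textbf{52} (2000), 1164--1191.

\bibitem{EHSSTW}
S.~Evington, S.~Hua, C.~Schafhauser, A.~Seth, A.~Tikuisis, and S.~White,
\emph{Regular simple nuclear $C^*$-algebras}, arXiv:2610.09390.

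\bibitem{GJS}
G.~Gong, X.~Jiang, and H.~Su, \emph{Obstructions to $\mathcal Z$-stability for
unital simple $C^*$-algebras}, Canad. Math. Bull. \textbf{43} (2000), 418--426.

\bibitem{G}
K.~R. Goodearl, \emph{Partially ordered abelian groups with interpolation}, Math.
Surveys Monogr. \textbf{20}, Amer. Math. Soc., 1986.

\bibitem{M}
J.~Mygind, \emph{Classification of certain simple $C^*$-algebras with torsion in
$K_1$}, Canad. J. Math. \textbf{53} (2001), 1223--1308.

\bibitem{RV}
M.~R{\o}rdam and J.~Villadsen, \emph{On the ordered $K_0$ group of universal,
free product $C^*$-algebras}, $K$-Theory \textbf{15} (1998), 307--322.

\bibitem{Th}
K.~Thomsen, \emph{Limits of certain subhomogeneous $C^*$-algebras}, M\'em. Soc.
Math. Fr. \textbf{71} (1997).

\bibitem{T}
A.~S. Toms, \emph{Strongly perforated $K_0$-groups of simple $C^*$-algebras},
Canad. Math. Bull. \textbf{46} (2003), 457--472.

\bibitem{V0}
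J.~Villadsen, \emph{The range of the Elliott invariant}, J. Reine Angew. Math.
\textbf{462} (1995), 31--55.

\bibitem{V1}
J.~Villadsen, \emph{Simple $C^*$-algebras with perforation}, J. Funct. Anal.
\textbf{154} (1998), 110--116.

\bibitem{V2}
J.~Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math.
Soc. \textbf{12} (1999), 1091--1102.

\end{thebibliography}

\end{document}
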